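\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exintro}{Example}
\numberwithin{equation}{subsection}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Berk}{\mathsf P}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Multiplier rigidity in positive characteristic]{Lipschitz continuity of iterates and multiplier rigidity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

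\begin{abstract}
McMullen proved that an algebraic family of complex rational maps with constant multipliers is trivial or consists of flexible Latt\`es maps. We prove this for maps of degree $d$ in characteristic $p>d$, together with Thurston's rigidity theorem for postcritically finite families. For $p\leq d$ we classify the separable families with constant multipliers; two further types occur. We do this by proving that, over a non-archimedean field of any characteristic, the iterates of a rational map without repelling cycles have a common Lipschitz constant.
\end{abstract}

\maketitle

\section*{Introduction}

Complex rational maps are rigid: one cannot move a conjugacy class in an algebraic family without moving the multiplier of some cycle. This is a theorem of McMullen \cite{McM}. The only exceptions are the flexible Latt\`es maps, which come from multiplication by an integer on a varying elliptic curve. McMullen's proof rests on Thurston's theorem \cite{DH} that postcritically finite maps cannot be deformed, with the same exceptions. Both statements make sense over any field, but their proofs use complex analysis. In this paper we determine what becomes of the first one in every characteristic. In large characteristic the outcome is the following.

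\begin{thmintro}\label{thm1}
Let $d\geq 2$ and let $k$ be an algebraically closed field of characteristic $p$, where $p>d$ or $p=0$.
\begin{itemize}
\item[(a)] There exists $n$ such that, flexible Latt\`es maps apart, only finitely many conjugacy classes of rational maps of degree $d$ over $k$ have prescribed multipliers in all periods up to $n$.
\item[(b)] A postcritically finite map of degree $d$ over $k$ is a flexible Latt\`es map or is conjugate to a map whose coefficients are algebraic over the prime field.
\end{itemize}
\end{thmintro}

Part (a) is a special case of Theorem~\ref{main}, which classifies the separable families with constant multipliers without any condition on $p$. The bound $p>d$ cannot be weakened to $p\geq d$; see Example~\ref{ex1}.

Here is the earlier work in positive characteristic that we know of. For $d=2$, part (a) follows from Silverman's description of the moduli space \cite{Sil}. Levy \cite{Levy} considers $p>d$. He obtains that a generic map is determined by its multipliers up to finitely many choices, and that the exceptional families give only finitely many multiplier spectra; he does not identify these families. Benedetto, Ingram, Jones and Levy \cite{BIJL} prove for $p>d$ that postcritically finite maps have multipliers algebraic over $\FF_p$, which gives (b) for $d=2$. In characteristic zero, Ji and Xie \cite{JX} gave a proof of McMullen's theorem which uses non-archimedean dynamics, but still ends with Thurston's theorem. Our proof uses no complex analysis, even for $p=0$.

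A family of maps is a single map over a function field. If its multipliers are constant, then it has no repelling cycle at any place of that field. We exploit this through the following local result.

\begin{thmintro}\label{thm2}
Let $f$ be a rational map of degree at least $2$ over a complete, algebraically closed, non-archimedean field $K$ of any characteristic. If $f$ has no repelling cycle in $\PP^1(K)$, then all iterates of $f$ are Lipschitz continuous on $\PP^1(K)$ with one and the same constant.
\end{thmintro}

The idea of the proof comes from Cluckers and Halupczok \cite{CH}. Their Lemma~4.2 considers two maps on a ball, each of which multiplies all distances by a constant factor (the Jacobian property). If the images meet and the factors differ, then the maps agree at some point, by Banach's fixed point theorem. A shortage of such points therefore forces derivatives to have equal size, outside finitely many exceptional balls. In \cite{CH} the shortage comes from definability. We apply the same reasoning to two iterates of $f$, for which such a point produces a repelling cycle. The difficulty is that the iterates have unbounded degree and may be wildly ramified, so that the Jacobian property is available only on very small balls. We overcome it with a bound on the number of exceptional balls which does not depend on the degree (Lemma~\ref{push}).

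Small characteristic does behave differently, as two examples show.

\begin{exintro}\label{ex1}
Let $p$ be odd and $f_t(z)=t(z-1)^p/z$ with $t\neq0$. Then $f_t^*(dz/z)=-dz/z$, so every cycle has multiplier $\pm1$, except for the fixed point $\infty$, whose multiplier is $0$. The critical points are $1$ and $\infty$, with local degrees $p$ and $p-1$, and $1\mapsto0\mapsto\infty$. A conjugacy between two of these maps must fix $1$, $0$ and $\infty$. Hence the $f_t$ are pairwise non-conjugate, and both parts of Theorem~\ref{thm1} fail for $d=p$.
\end{exintro}

\begin{exintro}\label{ex2}
Let $K$ have characteristic $p>0$ and let $f(z)=z(t+z^p)$ with $|t|>1$. Since $f'(z)=f(z)/z$, every cycle in $K^\times$ has multiplier $1$, and $0$ is the only repelling periodic point. The Julia set of $f$ in $\PP^1(K)$ also contains the preimage $(-t)^{1/p}$ of $0$. So repelling periodic points need not be dense in the Julia set in positive characteristic.
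\end{exintro}

\section{Some definitions over valued fields}

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with valuation ring $\cO$. We write $\|\cdot\|$ for the maximum norm on $K^2$. The chordal distance on $\PP^1(K)$ is
\[
\|x,y\|=\frac{|X\wedge Y|}{\|X\|\,\|Y\|},
\]
where $X,Y\in K^2$ represent $x,y$. It equals $|x-y|$ on $\cO$. By an \emph{isometry} we mean an element of $\PGL_2(\cO)$; these act transitively on $\PP^1(K)$. The open balls of radius $1$ are called \emph{residue classes}.

\begin{defn}[Lipschitz constants]
For $g\in K(z)$, let $\Lip(g)<\infty$ be the least Lipschitz constant of $g$ for the chordal distance. Put
\[
g^\#(z)=|g'(z)|\,\frac{\max(1,|z|)^2}{\max(1,|g(z)|)^2},
\]
extended continuously to $\PP^1(K)$, and $\ell(g)=\sup g^\#$.
\end{defn}

The function $g^\#$ satisfies the chain rule and equals $1$ for isometries, and $\ell(g)\leq\Lip(g)$. Suppose that $L\geq\max(1,\Lip(g))$ and that $x$ and $g(x)$ lie in $\cO$. Then $|g(z)-g(x)|<1$ for $|z-x|<1/L$. By Cauchy's estimates, on that ball
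\begin{equation}\label{taylor}
g(z)=\sum_{j\geq0}g_j(z-x)^j\quad\text{with}\quad |g_j|\leq L^j.
\end{equation}

\begin{defn}[Multipliers]
Let $f$ be a rational map of degree $d\geq2$ over an algebraically closed field, with iterates $f^n$. The \emph{multipliers in period $n$} are the derivatives of $f^n$ at its $d^n+1$ fixed points, counted with multiplicity. Over $K$, a cycle is \emph{repelling} if its multiplier has absolute value greater than $1$. The \emph{Julia set} consists of the points of $\PP^1(K)$ near which the iterates are not equicontinuous.
\end{defn}

We use the following standard facts about the Berkovich projective line $\Berk$ over $K$; see \cite[Chapters 2 and 9]{BR}. It is compact and contains $\PP^1(K)$ as a dense subset. The functions $|g|$, $g^\#$ and $\|\cdot,y\|$ extend continuously to it. Write $\zeta$ for the Gauss point. The components of $\Berk\setminus\{\zeta\}$ correspond to the residue classes. The points of type II are the points $\sigma(\zeta)$, where $\sigma$ is a map $z\mapsto ez$ with $0<|e|\leq1$ followed by an isometry; here $\sigma^\#(\zeta)=|e|$.

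A nonconstant $g$ fixes $\zeta$ if and only if its reduction is nonconstant. In that case $g^\#(\zeta)\leq1$, with equality if and only if the reduction is separable. For any nonconstant $g$, the preimages $\xi$ of a point $w$ of type II are of type II, and their multiplicities $m_g(\xi)$ add up to $\deg g$. If $N_g$ denotes the norm of the field extension defined by $g$, then
\begin{equation}\label{norm}
\sum_{g(\xi)=w}m_g(\xi)\log|\theta(\xi)|=\log|(N_g\theta)(w)|\quad\text{for }\theta\in K(z)^\times.
\end{equation}

\section{Rational maps over function fields}

Let $k$ be an algebraically closed field of characteristic $p\geq0$, and let $F$ be the function field of a smooth projective curve over $k$. We replace $F$ by a finite extension whenever this is convenient.

By \cite{Sil}, there is an affine scheme $M_d$ of finite type over $\ZZ$ whose points over any algebraically closed field are the conjugacy classes of maps of degree $d$. The elementary symmetric functions of the multipliers in each period are regular functions on $M_d$.

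\begin{defn}[Families]
A \emph{family} is a map $f\in F(z)$ of degree $d\geq2$. It is \emph{isotrivial} if it is conjugate over $\overline F$ to a map in $k(z)$, that is, if its class lies in $M_d(k)$. It is \emph{isospectral} if all its multipliers lie in $k$.
\end{defn}

An inseparable map has all multipliers equal to zero, so we consider separable maps only. If $f=P/Q$ in lowest terms, homogenize $P'Q-PQ'$ to a form $W$ of degree $2d-2$. Its divisor is the ramification divisor $R$ of $f$. The map is \emph{postcritically finite} if all points of $R$ are preperiodic.

\begin{defn}[Flexible Latt\`es maps]
A \emph{flexible Latt\`es map} is a map conjugate, over an algebraic closure, to the map induced on $E/\{\pm1\}$ by $x\mapsto mx+b$. Here $E$ is an elliptic curve, $m\in\ZZ$, $|m|\geq2$ and $2b=0$.
\end{defn}

\begin{defn}[Semi-invariant differentials]
Let $N\geq1$. A differential $\omega=h(z)\,dz^N$ with $h\in\overline F(z)^\times$ is \emph{semi-invariant} for $f$ if $f^*\omega=\lambda\omega$ for some $\lambda\in k^\times$.
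\end{defn}

We recall some potential theory from \cite[Sections 10.1 and 10.2]{BR}. For a place $v$ of $F/k$ put $|\cdot|_v=\exp(-\ord_v)$, and let $K_v$ be the completion of an algebraic closure of $F_v$. Choose a homogeneous lift $\Phi$ of a family $f$. The functions
\[
u_{n,v}(x)=d^{-n}\log\|\Phi^n(X)\|_v-\log\|X\|_v
\]
extend continuously to the Berkovich line over $K_v$ and converge uniformly to a function $u_v$. The probability measures $\mu_{n,v}=d^{-n}(f^n)^*\delta_\zeta$ converge weakly to an $f$-invariant measure $\mu_v$, and
\begin{equation}\label{pot}
\int\log\|x,y\|_v\,d\mu_{n,v}(x)=u_{n,v}(y)-u_{n,v}(\zeta)\quad\text{for }y\in\PP^1(K_v).
\end{equation}
The canonical height $\hat h(x)=\sum_v(\log\|X\|_v+u_v(x))$ extends in the usual way to a nonnegative function on $\PP^1(\overline F)$. For a nonzero form $A$ of degree $e$ over $F$ one has the Mahler formula
\begin{equation}\label{mahler}
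\sum_v\int\Big(\log\frac{|A(X)|_v}{\|X\|_v^e}-e\,u_v\Big)\,d\mu_v=\sum_{A(x)=0}\hat h(x),
\end{equation}
with roots counted with multiplicity; all integrals are finite and almost all vanish. Indeed, it suffices to treat $A(X)=X\wedge Y$. The term at $v$ is then $\log\|Y\|_v+u_v(y)-\log|\operatorname{Res}\Phi|_v/(d^2-d)$, by the normalization of the Arakelov--Green function in \cite[Section 10.2]{BR}, and one applies the product formula.

We also need the following result, which holds in every characteristic.

\begin{thm}[Baker, \cite{Baker}]\label{baker}
If the family $f$ is not isotrivial, then a point $x\in\PP^1(\overline F)$ satisfies $\hat h(x)=0$ if and only if it is preperiodic.
\end{thm}

\section{The main results}

\begin{thm}[Isospectral families]\label{main}
Let $f$ be a separable isospectral family which is not isotrivial. Then $f$ is postcritically finite. After a conjugation over $\overline F$ one has $f\circ\pi=\pi\circ g$, where $g$ and $\pi$ are of one of the following types.
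\begin{enumerate}
\item One has $p\neq2$, the map $\pi$ is the quotient of an elliptic curve by $\pm1$, and $g(x)=mx+b$ with $m\in\ZZ$ and $2b=0$.
\item One has $p>0$, $g(u)=\alpha u+h(u^p)$ and $\pi(u)=u^N$, with $\alpha\in k^\times$, $h\in\overline F(u)$, and $N\geq1$ prime to $p$.
\item One has $p>0$ and $g(u)=u^mh(u^p)$, with $m$ prime to $p$ and $h\in\overline F(u)$. Either $\pi(u)=u$, or $p\neq2$ and $\pi(u)=u+1/u$.
\end{enumerate}
If $p>d$ or $p=0$, then only type (1) occurs, so that $f$ is a flexible Latt\`es map.

Conversely, a separable family of one of these types has all its multipliers in $k$, except possibly, in type (3), those of the cycles through $\pi(0)$ and $\pi(\infty)$.
\end{thm}

Thus the new families come from the additive and the multiplicative group, through maps which are endomorphisms up to a $p$-th power. Example~\ref{ex2} shows that the exception in the converse is needed.

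\begin{thm}[Postcritically finite families]\label{pcf}
Suppose that $p>d$ or $p=0$. Then a postcritically finite family of degree $d$ is isotrivial or is a flexible Latt\`es map.
\end{thm}

We do not classify the postcritically finite families with $p\leq d$. They need not be isospectral, as $z^p+tz$ shows.

The next result contains Theorem~\ref{thm2}.

\begin{thm}[Lipschitz continuity of iterates]\label{lip}
For $f\in K(z)$ of degree at least $2$, the following are equivalent:
\begin{itemize}
\item[(a)] $f$ has no repelling cycle;
\item[(b)] $\sup_n\Lip(f^n)<\infty$;
\item[(c)] the Julia set of $f$ in $\PP^1(K)$ is empty.
\end{itemize}
\end{thm}

This is related to Hsia's conjecture \cite{Hsia} that repelling periodic points are dense in the Julia set. Over $\CC_p$, B\'ezivin \cite{Bez} reduced that conjecture to the implication from (a) to (c). The conjecture has been proved for maps with positive Lyapunov exponent \cite{Oku} and for maps with coefficients algebraic over $\QQ_p$ \cite{FNW}; see also \cite{Truong} for cubic maps, and \cite{Luo}, \cite{FRL} for maps without wild ramification. For Theorem~\ref{main} we need Theorem~\ref{lip} in characteristic $p$ with arbitrary ramification. There the density statement itself is false, by Example~\ref{ex2}.

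Theorem~\ref{lip} rests on the following substitute for \cite[Lemma~4.2]{CH}. One may compare it with Benedetto's islands theorem \cite{Ben}, but it does not ask for a ball which is mapped bijectively onto a large one.

\begin{prop}[Coincidence points]\label{coinc}
For all $L\geq1$ and $0<\rho\leq1$ there exists $\Lambda_0$ with the following property. Let $g\in K(z)$ satisfy $\Lambda:=\ell(g)\geq\Lambda_0$ and $\Lip(g)\leq\Lambda^3$. Then there is a point $x\in\PP^1(K)$ with $g^\#(x)=\Lambda$ such that, whenever $\varphi_1,\dots,\varphi_{200}\in K(z)$ satisfy
\[
\Lip(\varphi_i)\leq L\quad\text{and}\quad\|\varphi_i(x),\varphi_j(x)\|\geq\rho\ \text{ for }i\neq j,
\]
there exist $i$ and $z\in\PP^1(K)$ with $g(z)=\varphi_i(z)$ and $g^\#(z)\geq\Lambda^{1/2}$.
\end{prop}

The value $200$ is of no importance. What matters is that neither this number nor $\Lambda_0$ depends on the degree of $g$.

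\section{Proofs of the main results}

We begin with three lemmas over $K$. The first one passes from local to global Lipschitz constants.

\begin{lem}\label{locglob}
Let $f\in K(z)$ and $L\geq\max(1,\Lip(f))$, and put $\Lambda_n=\max_{0\leq j\leq n}\ell(f^j)$. Then $\Lip(f^n)\leq(L\Lambda_n)^2$.
\end{lem}

\begin{proof}
For all $x,y$ one has
\[
\|f(x),f(y)\|\leq\max\big(f^\#(x)\|x,y\|,\ L^2\|x,y\|^2\big).
\]
This is trivial if $\|x,y\|\geq1/L$, and otherwise it follows from (\ref{taylor}) after applying isometries. Put $r_j=\|f^j(x),f^j(y)\|$. Iterating the inequality and using the chain rule gives
\[
r_j\leq\Lambda_n\max\big(r_0,\ L^2r_0^2,\dots,L^2r_{j-1}^2\big)\quad\text{for }j\leq n.
\]
Note that $\Lambda_n\geq1$. If $r_0\leq(L\Lambda_n)^{-2}$, then $r_j\leq\Lambda_nr_0$ for all $j\leq n$, by induction. Otherwise $r_n\leq1\leq(L\Lambda_n)^2r_0$.
\end{proof}

\begin{lem}\label{push}
Let $G,h\in K(z)$ with $G$ nonconstant and $h\neq0$, and let $\kappa\geq1$ be an integer. Suppose that at every point of $\PP^1(K)$ the pole order of $h$ is at most $\kappa$ times that of $G$. For $y\in K$ and $r>0$ put
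\[
M(y,r)=\sup\{|h(z)|\mid z\in\PP^1(K),\ |G(z)-y|\leq r\}.
\]
\begin{itemize}
\item[(a)] For fixed $y$, $\log M(y,r)$ is a convex function of $\log r$.
\item[(b)] Let $0<r,\rho\leq1$, and let $y_1,\dots,y_s\in\cO$ have mutual distances at least $\rho$. Then $M(y_i,r)\geq\rho^\kappa r^{\kappa/s}M(0,1)$ for some $i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $A$ be the ring of rational functions which are regular away from the poles of $G$. It is the integral closure of $K[G]$ in $K(z)$, and it is free over $K[G]$ of rank $e=\deg G$. Let
\[
T^e+c_1(G)T^{e-1}+\dots+c_e(G),\qquad c_j\in K[w],
\]
be the characteristic polynomial of multiplication by $h$ on $A$. The function $h/G^\kappa$ is regular at the poles of $G$, so it is integral over the local ring of $K(G)$ at $G=\infty$. Hence $\deg c_j\leq\kappa j$.

For $w\in K$, the eigenvalues of $h$ on $A/(G-w)A$ are the values of $h$ on $G^{-1}(w)$. The largest of their absolute values is $\max_j|c_j(w)|^{1/j}$, by the Newton polygon. Therefore
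\[
M(y,r)=\max_j|c_j|_{y,r}^{1/j},\quad\text{where}\quad\Big|\sum_i a_i(w-y)^i\Big|_{y,r}=\max_i|a_i|r^i.
\]
This proves (a).

For (b), choose $j$ with $M(0,1)=|c_j|_{0,1}^{1/j}$. The open balls of radius $\rho$ around the $y_i$ are disjoint, so one of them, say the one around $y_i$, contains at most $\kappa j/s$ roots of $c_j$. For a root $a$ of $c_j$, the quotient $|w-a|_{y_i,r}/|w-a|_{0,1}$ is at least $r$ if $a$ lies in this ball, and at least $\rho$ otherwise. Multiply over the roots.
\end{proof}

\begin{lem}\label{maxpt}
Let $g\in K(z)$ and $\Lambda=\ell(g)>1$. After composing $g$ on the right with an isometry, one has $g^\#(0)=\Lambda$, and there exists $0<\delta\leq1/\Lambda$ with the following property. For every finite set $Y\subset\PP^1(K)$ there exists $a\in K$ with $|a|=\delta$ such that $g$ maps the ball $|z-a|<\delta$ into a residue class disjoint from $Y$.
\end{lem}

\begin{proof}
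Let $V$ be a component of $\Berk\setminus g^{-1}(\zeta)$. After an isometry of the target we have $|g|<1$ on $V$. Then $g^\#=\max(|g'|,|z^2g'|)$ on $V$, and $g'$ and $z^2g'$ have no poles in $V$. By the maximum principle, $g^\#$ is bounded on $V$ by its values on $\partial V$. So $g^\#(\xi)=\Lambda$ for some $\xi\in g^{-1}(\zeta)$.

After an isometry of the source, $\xi$ is the image of $\zeta$ under $z\mapsto ez$, with $\delta:=|e|\leq1$. The map $z\mapsto g(ez)$ fixes $\zeta$. Hence $\delta\Lambda\leq1$, and this map has nonconstant reduction. Consider the open balls of radius $\delta$ in $e\cO$. On all but finitely many of them, $g^\#$ equals $\Lambda$ and $g$ takes its values in the single residue class prescribed by the reduction. Infinitely many residue classes occur in this way. It remains to translate a point of one of these balls to $0$.
\end{proof}

In the next proof, Lemma~\ref{push} is applied to a derivative multiplied by a weight. The weight ensures that the points we find stay close to $x$.

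\begin{proof}[Proof of Proposition~\ref{coinc}]
Throughout, $\Lambda$ is large in terms of $L$ and $\rho$. Normalize $g$ as in Lemma~\ref{maxpt} and take $x=0$. Given the $\varphi_i$, put $y_i=\varphi_i(0)$, and choose $a$ for the set $Y=\{g(0),y_1,\dots,y_{200}\}$. Compose $g$ and all $\varphi_i$ with an isometry which sends $g(a)$ to $\infty$. Then $a$ is a pole of $g$, the set $Y$ lies in $\cO$, and $|g'(0)|=\Lambda$. Put
\[
\Omega=\{z\in K\mid|g(z)|\leq1\},\qquad q(z)=\Big(\frac a{z-a}\Big)^{12}.
\]
On $\Omega$ we have $|g'|\leq\Lambda$ and $|z-a|\geq\delta$. So on $\Omega$ we also have $|q|\leq1$ and $|z|\leq|z-a|=\delta|q(z)|^{-1/12}$. In particular,
\begin{equation}\label{near}
|z|\leq\Lambda^{-23/24}\quad\text{if }z\in\Omega\text{ and }|q(z)|\geq\Lambda^{-1/2}.
\end{equation}
For any separable $G$ with a pole at $a$, Lemma~\ref{push} applies to $G$ and $h=qG'$ with $\kappa=14$. Moreover $h(\infty)=0$ if $G(\infty)$ is finite, so we may ignore $z=\infty$ below.

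Firstly, we choose $i$. Take $G=g$, so that $M(0,1)=\Lambda$. By Lemma~\ref{push}(b), there exists $i$ with $M(y_i,\Lambda^{-1/2})\geq\rho^{14}\Lambda^{1-7/200}$. Since $7/200<1/26$, there exists $z_1\in\Omega$ with
\[
|g(z_1)-y_i|\leq\Lambda^{-1/2},\qquad|q(z_1)g'(z_1)|\geq\Lambda^{25/26}.
\]
Then $|g'(z_1)|\geq\Lambda^{25/26}$, and $|z_1|\leq\Lambda^{-23/24}$ by (\ref{near}).

Secondly, we find a point where $g$ and $\varphi:=\varphi_i$ are very close. Let $P$ be the Taylor polynomial of $\varphi$ at $0$ of order $6$. From now on $G=g-P$, and $M$ refers to $G$ and $h=qG'$. By (\ref{taylor}), for $|z|\leq1/L$ we have $|P(z)-y_i|\leq L|z|$ and $|P'(z)|\leq L$. Hence $|G(z_1)|\leq\Lambda^{-1/2}$ and $|G'(z_1)|=|g'(z_1)|$, so that
\[
M(0,\Lambda^{-1/2})\geq\Lambda^{25/26}.
\]
Now let $z\in K$ satisfy $|G(z)|\leq1$. If $|z|\leq1/L$, then $z\in\Omega$ and $|G'(z)|\leq\Lambda$, so $|h(z)|\leq\Lambda$. If $|z|>1/L$, then $|g(z)|\leq(L|z|)^6$ and $|P'(z)|\leq L(L|z|)^5$. Since $g^\#\leq\Lambda$, this gives $|G'(z)|\leq\Lambda(L|z|)^{12}$. Also $|q(z)|=(\delta/|z|)^{12}$, and therefore
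\begin{equation}\label{far}
|h(z)|\leq\Lambda(L\delta)^{12}\leq L\quad\text{if }|G(z)|\leq1\text{ and }|z|>1/L.
\end{equation}
Thus $M(0,1)\leq\Lambda$, and Lemma~\ref{push}(a) yields
\[
M(0,\Lambda^{-6})\geq M(0,\Lambda^{-1/2})^{12}M(0,1)^{-11}\geq\Lambda^{7/13}.
\]
So there exists $z_2$ with $|G(z_2)|\leq\Lambda^{-6}$ and $|h(z_2)|\geq\Lambda^{1/2}$. By (\ref{far}) we have $|z_2|\leq1/L$, so $z_2\in\Omega$. It follows that $|g'(z_2)|=|G'(z_2)|\geq\Lambda^{1/2}$ and $|q(z_2)|\geq\Lambda^{-1/2}$. By (\ref{taylor}) and (\ref{near}),
\[
|\varphi(z_2)-P(z_2)|\leq(L\Lambda^{-23/24})^7\leq\Lambda^{-6}.
\]

Thirdly, we apply Banach's fixed point theorem. Expand
\[
\Delta:=g-\varphi=\sum_{j\geq0}\Delta_j(z-z_2)^j.
\]
We have shown that $|\Delta_0|\leq\Lambda^{-6}$, and $|\Delta_1|\geq\Lambda^{1/2}$ since $|\varphi'(z_2)|\leq L$. By (\ref{taylor}) and the bound on $\Lip(g)$, we have $|\Delta_j|\leq\Lambda^{3j}$. Hence $|\Delta_j|\Lambda^{-6(j-1)}\leq1$ for $j\geq2$. So $z\mapsto z-\Delta(z)/\Delta_1$ is a contraction of the ball $|z-z_2|\leq\Lambda^{-6}$ into itself, and $|\Delta'|=|\Delta_1|$ on this ball. Its fixed point $z$ satisfies $g(z)=\varphi(z)\in\cO$ and $g^\#(z)=|g'(z)|=|\Delta_1|\geq\Lambda^{1/2}$.
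\end{proof}

\begin{proof}[Proof of Theorem~\ref{lip}]
Clearly (b) implies (c). Repelling cycles lie in the Julia set, so (c) implies (a). Assume (a) and put $L=\max(2,\Lip(f))^{200}$.

Let $1\leq m<200$, let $b$ be a fixed point of $f^m$, and let $B_b$ be the closed ball of radius $L^{-2}$ around $b$. Since $(f^m)^\#(b)\leq1$, it follows from (\ref{taylor}) that $f^m(B_b)\subset B_b$ and that $(f^m)^\#\leq1$ on $B_b$. Hence $(f^n)^\#\leq L$ on $B_b$ for all $n$.

Let $\Phi$ be a lift of $f$. Factoring the nonzero form $\Phi^m(Y)\wedge Y$ gives $\|f^m(y),y\|\geq c\prod_b\|y,b\|$ for some $c>0$, where $b$ runs over the fixed points of $f^m$ with multiplicity. So there exists $0<\rho\leq1$ such that $\|f^m(y),y\|<\rho$, with $1\leq m<200$, forces $y$ to lie in one of the balls $B_b$. Consequently, if $n>200$ and $(f^n)^\#(x)>L^2$, then the points $f(x),\dots,f^{200}(x)$ have mutual distances at least $\rho$.

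By Lemma~\ref{locglob} it suffices to bound the numbers $\Lambda_n$. Suppose that they are unbounded. Then we can choose $n>200$ such that $\Lambda:=\ell(f^n)$ equals $\Lambda_n$ and exceeds both $L^2$ and the threshold of Proposition~\ref{coinc}. Lemma~\ref{locglob} gives $\Lip(f^n)\leq\Lambda^3$. So the proposition applies to $g=f^n$ and $\varphi_i=f^i$. We obtain $i\leq200$ and $z$ with
\[
f^n(z)=f^i(z),\qquad(f^n)^\#(z)>L\geq(f^i)^\#(z).
\]
By the chain rule, $f^i(z)$ is a repelling fixed point of $f^{n-i}$. This contradicts (a).
\end{proof}

We now return to function fields. The next proof writes $\log f^\#$ as a martingale difference plus a coboundary and a constant. This device is due to Gordin \cite{Gor}. That the absence of fluctuations of the derivative singles out special maps is the theme of Zdunik's theorem \cite{Zd}, of which \cite{FRL} gives a non-archimedean counterpart. The first step of the proof is a form of DeMarco's formula for the Lyapunov exponent \cite{DeM}.

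\begin{prop}\label{diff}
Let $f$ be a separable family which is not isotrivial. Suppose that
\begin{itemize}
\item[(i)] $f$ is isospectral, or
\item[(ii)] $f$ is postcritically finite, and $p>d$ or $p=0$.
\end{itemize}
Then $f$ is postcritically finite and has a semi-invariant differential.
\end{prop}

\begin{proof}
In case (i), $f$ has no repelling cycle over any $K_v$. By Theorem~\ref{lip} and continuity, there are constants $C_v$ such that
\begin{equation}\label{upper}
\log(f^n)^\#\leq C_v\quad\text{on the Berkovich line over $K_v$, for all }n.
\end{equation}
Since $\mu_v$ is invariant, $\int\log f^\#\,d\mu_v\leq C_v/n$ for all $n\geq1$, so this integral is at most $0$. On the other hand $f^\#(x)=|W(X)|_v\|X\|_v^2/\|\Phi(X)\|_v^2$, which can be rewritten as
\[
\log f^\#=\log\frac{|W(X)|_v}{\|X\|_v^{2d-2}}-(2d-2)u_v+2(u_v\circ f-u_v).
\]
Integrating and using (\ref{mahler}) gives $\sum_{W(c)=0}\hat h(c)\leq0$. By Theorem~\ref{baker}, $f$ is postcritically finite.

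In case (ii) we have instead, at every place,
\begin{equation}\label{lower}
\log(f^n)^\#(\xi)\geq0\quad\text{whenever }f^n(\xi)=\zeta.
\end{equation}
Indeed, write $\xi=\sigma(\zeta)$ with $\sigma$ of degree one and $\sigma^\#(\zeta)\leq1$. By inserting changes of coordinates, we can write $f^n\circ\sigma$ as a composite of maps of degree $d$ which fix $\zeta$. Their reductions have degree at most $d$, so they are separable. Hence $(f^n\circ\sigma)^\#(\zeta)=1$, and (\ref{lower}) follows.

From here on we treat both cases together. The forward orbits of the critical values form a finite set $Z$. The operator $f_*$ on $\QQ^Z$ has $\ell^1$-norm $1$, so
\[
D:=(d-f_*)^{-1}f_*R=\sum_{j\geq1}d^{-j}f^j_*R
\]
is an effective divisor with rational coefficients. Its degree is $2$. Choose $N\geq1$ with $ND$ integral, and $\omega=h(z)\,dz^N$ with divisor $-ND$. We may assume that $\omega$ and the points of $Z$ are defined over $F$. The rational function $\theta=f^*\omega/\omega$ satisfies
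\[
\dv\theta=N(R+D-f^*D),\qquad f_*\dv\theta=N(f_*R+f_*D-dD)=0.
\]
So the poles of $\theta$ are preperiodic, and $c:=N_f\theta$ lies in $F^\times$. We will show that $\theta\in k$. An extension of the constant field affects neither this assertion nor the hypotheses, so we may suppose that $k$ is uncountable.

Fix a place $v$. Put $\psi=\log|\theta|_v$ and $\beta=\log\big(|h|_v\max(1,|z|_v)^{2N}\big)$. Then
\[
\psi=N\log f^\#+\beta\circ f-\beta.
\]
Up to a constant, $\beta$ is a linear combination of the nonpositive functions $\log\|\cdot,y\|_v$ with $y\in Z$. By (\ref{pot}), the integrals $\int|\beta|\,d\mu_{n,v}$ are therefore bounded independently of $n$.

Define a random backward orbit as follows. Put $\xi_0=\zeta$, and let $\xi_{n+1}$ be the preimage $\xi$ of $\xi_n$ with probability $m_f(\xi)/d$. Then $\xi_n$ has law $\mu_{n,v}$. Put
\[
S_n=\sum_{j=1}^n\psi(\xi_j)=N\log(f^n)^\#(\xi_n)+\beta(\zeta)-\beta(\xi_n).
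\]
By (\ref{norm}), the conditional expectation of $\psi(\xi_{n+1})$ given $\xi_0,\dots,\xi_n$ is $d^{-1}\log|c|_v$. In case (i), the positive parts of the $S_n$ have bounded expectation by (\ref{upper}), so $\log|c|_v\leq0$. In case (ii), the negative parts have bounded expectation by (\ref{lower}), so $\log|c|_v\geq0$. In either case the product formula gives $\log|c|_v=0$ for every $v$.

Thus $(S_n)$ is a martingale of mean zero, and it is bounded in $L^1$. By Doob's convergence theorem it converges almost surely, so $\psi(\xi_n)\to0$ almost surely. The function $\min(1,|\psi|)$ is continuous on the Berkovich line. Hence
\[
\int\min(1,|\psi|)\,d\mu_v=\lim_n\int\min(1,|\psi|)\,d\mu_{n,v}=0.
\]
We have shown that $|\theta|_v=1$ holds $\mu_v$-almost everywhere, for every $v$.

Suppose that $\theta\notin F$, and let $t\in k$. Apply (\ref{mahler}) to the numerator and the denominator of $\theta-t$ and subtract. The poles have height zero and $|t|_v\leq1$, so
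\[
\sum_{\theta(x)=t}\hat h(x)=\sum_v\int\log|\theta-t|_v\,d\mu_v\leq0.
\]
By Theorem~\ref{baker}, the uncountable set $\theta^{-1}(k)$ consists of preperiodic points. But a map of degree at least $2$ has only countably many of them. So $\theta\in F$. As $|\theta|_v=1$ for all $v$, we get $\theta\in k^\times$.
\end{proof}

\begin{prop}\label{class}
Let $f$ be a separable family which is not isotrivial and has a semi-invariant differential. Then $f$ is of one of the three types of Theorem~\ref{main}. If $p>d$ or $p=0$, it is of type (1).
\end{prop}

\begin{proof}
We work over $\overline F$. First note that a semi-invariant differential $\omega=h(z)\,dz^N$ has no zeros. Indeed, pushing forward the identity $\dv\omega=f^*\dv\omega+NR$ and iterating gives
\[
\dv\omega=-N\sum_{j=1}^nd^{-j}f_*^jR+d^{-n}f_*^n\dv\omega,
\]
and the coefficients of the last term tend to $0$. This remark applies to every separable map of degree at least $2$.

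Choose $\omega$ with $N$ minimal, so that $(h\circ f)(f')^N=\lambda h$ with $\lambda\in k^\times$. For no prime $l$ dividing $N$ is $h$ an $l$-th power, since an $l$-th root of $\omega$ would be semi-invariant. If $p>0$ divided $N$, then $dh/h$ would therefore be nonzero, and it would be invariant under $f$, contrary to minimality. So $p$ does not divide $N$, and $y^N=h(z)$ defines a connected, tamely ramified cyclic cover $\pi\colon X\to\PP^1$ of degree $N$, with $X$ smooth and projective.

Choose $\alpha\in k$ with $\alpha^N=\lambda$, and put
\[
\eta=y\,dz,\qquad g(z,y)=\big(f(z),\ \alpha y/f'(z)\big).
\]
Then $g\colon X\to X$ is separable of degree $d$, and $\pi\circ g=f\circ\pi$ and $g^*\eta=\alpha\eta$. A generator $\sigma$ of the Galois group of $\pi$ commutes with $g$ and multiplies $\eta$ by a primitive $N$-th root of unity $\varepsilon$. By the Riemann--Hurwitz formula for $g$, the genus of $X$ is at most $1$.

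Suppose that the genus is $1$. Since $X/\langle\sigma\rangle=\PP^1$, the map $\sigma$ is not a translation. So it has a fixed point, which we take as the origin. Then $g$ is an isogeny followed by the translation by a point $b$ fixed by $\sigma$; in particular $b$ is a torsion point. If $j(X)\in k$, then $X$, its endomorphisms and its torsion points are defined over $k$, and $f$ is isotrivial. So $j(X)$ is transcendental over the prime field, and $\operatorname{End}X=\ZZ$. Hence $\sigma=-1$ and $N=2$, and $f$ is of type (1).

Suppose that the genus is $0$. By the first paragraph, applied to $g$, the form $\eta$ has no zeros. So in a suitable coordinate $u$ it is $du$ or a constant multiple of $du/u$.

In the first case $g'=\alpha$, so $p>0$ and $g(u)=\alpha u+h_1(u^p)$ with $h_1$ nonconstant. Also $\sigma(u)=\varepsilon u+b$, and we can arrange $b=0$ by a translation. This is type (2). Here $g$ has a pole of order at least $p$, so $p\leq d$.

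In the second case $dg/g=\alpha\,du/u$. Comparing residues shows that $\alpha$ is the image in $k$ of $m=\ord_0g$. So $g/u^m$ has derivative zero. The map $\sigma$ preserves $\{0,\infty\}$. Either $\sigma(u)=bu$, in which case $\varepsilon=1$ and $N=1$; or $\sigma(u)=b/u$, in which case $N=2$ and we can arrange $b=1$. For $p>0$ this is type (3).

Finally, let $p>d$ or $p=0$ in the second case. The order of $g$ at any point other than $0$ and $\infty$ is divisible by $p$, hence zero. So $g(u)=cu^{\pm d}$. If $N=1$ we can arrange $c=1$ by scaling, and if $N=2$ then $c^2=1$ because $g$ commutes with $\sigma$. Thus $f$ is isotrivial, which was excluded.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{pcf}]
Propositions~\ref{diff} and~\ref{class} give everything but the converse in Theorem~\ref{main}. For the converse, let $\eta$ be a nonzero regular differential on the elliptic curve, or $du$, or $du/u$, according to the type, and let $N=\deg\pi$. Then $\eta^N$ is invariant under the Galois group of $\pi$, and it descends to a differential $\omega$ with $f^*\omega=\lambda\omega$ for some $\lambda\in k^\times$.

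Let $x$ be a fixed point of $f^n$ with multiplier $\tau\neq0$. Comparing leading coefficients at $x$ gives $\tau^{N+\ord_x\omega}=\lambda^n$. So $\tau\in k$ unless $\ord_x\omega=-N$. Since $\pi$ is tamely ramified, the latter means that $\eta$ has a simple pole above $x$. This happens only in type (3), for $x=\pi(0)$ or $x=\pi(\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Under the hypothesis on $p$, all maps of degree $d$ are separable.

(a) The pairs of classes with the same multipliers in all periods up to $n$ form a closed subset of $M_d\times M_d$ over $k$. These subsets decrease with $n$, so they stabilize at some $n$. Let $V\subset M_d$ be the set of classes with prescribed multipliers in periods up to this $n$. Then all multipliers are constant on $V$.

The flexible Latt\`es maps form a constructible subset of $M_d$, since they come from the Legendre family and finitely many choices of $m$ and $b$. If the complement of this subset in $V$ were infinite, it would contain a locally closed curve. The generic point of that curve would give an isospectral family which is neither isotrivial nor a flexible Latt\`es map. This contradicts Theorem~\ref{main}.

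(b) Suppose that the class of the map is not algebraic over the prime field. Let $t_1,\dots,t_s$ be a transcendence basis of the field generated by its coordinates in $M_d$, and let $k_0$ be the algebraic closure in $k$ of the field generated by $t_1,\dots,t_{s-1}$. The map is conjugate to a family over a finite extension of $k_0(t_s)$, and this family is not isotrivial. By Theorem~\ref{pcf}, it is a flexible Latt\`es map.
\end{proof}

\end{document}
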